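\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,chngcntr,enumitem,hyperref}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{notation}{Notation}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\m}{\mathfrak m}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\Car}{\mathsf C}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
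\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\mult}{mult}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\ }
\setlist[enumerate]{label=\textup{(\roman*)}}

\begin{document}
\title[Jets of direct images of pluricanonical bundles]
{On the generic very ampleness and the jets of direct images of pluricanonical bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{pluricanonical bundles, Fujita's conjecture, jets, Seshadri constants}

\begin{abstract}
We prove both halves of Fujita's conjecture, freeness and very ampleness, for direct images of log-pluricanonical bundles on a dense open subset of an $n$-dimensional base. The twists, $k(n+1)$ and $k(n+1)+1$, are optimal. Every two further orders of jets cost only $n+1$ more copies of the polarisation. As a consequence, the Ein--K\"uchle--Lazarsfeld bound $1/n$ for Seshadri constants at very general points improves to $2/(n+1)$.
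\end{abstract}
\maketitle

\subsection{Introduction}

This paper is about the twist that a direct image of a pluricanonical bundle needs in order to separate jets at a general point. Varieties are complex unless we explicitly reduce modulo $p$.

\begin{notation}
A sheaf $\F$ \emph{separates $s$-jets} at $x$ if $H^0(\F)\to\F/\m_x^{s+1}\F$ is onto. For $n\ge1$ and $s\ge0$ we put
\[N_s=n+s+\lfloor s/2\rfloor(n-1).\]
Thus $N_0=n$, $N_1=n+1$ and $N_{s+2}=N_s+n+1$.
\end{notation}

The expected answer is the following. Its case $s=0$ is the generic form of the conjecture of Popa and Schnell \cite[Conjecture 1.3]{PS}.

\begin{conjecture}\label{conj}
Let $f\colon Y\to X$ be a surjective morphism of smooth projective varieties, let $n=\dim X$, and let $L$ be ample on $X$. Then $f_*\omega_Y^{\otimes k}\otimes L^{\otimes l}$ separates $s$-jets at a general point for $l\ge k(n+1)+s$.
\end{conjecture}

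The identity of $\PP^n$ shows that no smaller bound is possible. For globally generated $L$ the statement follows from Castelnuovo--Mumford regularity \cite{PS,SZ}. For arbitrary ample $L$, Dutta \cite[Theorem A]{Dut} proved generic generation, also for klt pairs, when $l\ge k\big(\binom{n+1}2+1\big)$, and when $l\ge k(n+1)$ if $n\le4$. Our main result settles Conjecture \ref{conj} for $s\le1$ in all dimensions, and gives a bound for every $s$.

\begin{introthm}\label{A}
Let $f\colon Y\to X$ be a surjective morphism of projective varieties with $\dim X=n$, and let $L$ be a nef and big line bundle on $X$. Let $(Y,\Delta)$ be a log canonical pair, and let $k\ge1$ be such that $P=k(K_Y+\Delta)$ is Cartier. Then $f_*\OO_Y(P)\otimes L^{\otimes l}$ separates $s$-jets at a general point of $X$ whenever
\[l\ge k(n+1)+s+\lfloor s/2\rfloor(n-1).\]
\end{introthm}

\step{Earlier results.}
Deng \cite{Den}, and Dutta and Murayama \cite{DM} in the log canonical case, obtained generic generation for $l\ge k(n+1)+n^2-n$. The quadratic term is halved in \cite{Iwa}, and in \cite{DM} for klt pairs. Jets have been treated through Seshadri constants \cite{Den,FM}. With the estimate of \cite{EKL}, that method needs $l>n(n+s)$ even for $k=1$. When $f$ is the identity, Han \cite{Han} recently found linear bounds for freeness and for the separation of points, and Fujita's freeness conjecture was then proved in \cite{OAI}. The case $s=0$ of Theorem \ref{A} adapts the method of \cite{OAI}. The main point here is the case $s\ge1$, where first jets cost a single extra copy of $L$.

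The same twist separates points, so the very ampleness half of Fujita's conjecture holds generically for direct images.

\begin{introthm}\label{B}
In the setting of Theorem \ref{A}, let $l\ge k(n+1)+1$ and $\F=f_*\OO_Y(P)\otimes L^{\otimes l}$. There is a dense open set $U\subset X$ such that $H^0(\F)$ maps onto $\F/\m_x\m_y\F$ for all $x,y\in U$, equal or not.
\end{introthm}

For sheaves of rank greater than one, separation of points does not imply separation of first jets, even generically. The higher jets in Theorem \ref{A} already have a consequence when $f$ is the identity.

\begin{introcor}\label{C}
A nef and big line bundle $L$ on an $n$-dimensional projective variety has Seshadri constant $\varepsilon(L;x)\ge 2/(n+1)$ at a very general point $x$.
\end{introcor}

Ein, K\"uchle and Lazarsfeld proved the bound $1/n$ and conjectured the bound $1$, which is known on surfaces \cite{EL}. For ample $L$, Nakamaye \cite{Nak} obtained $1/2$ for $n=3$ and $(3n+1)/(3n^2)$ for $n\ge4$. We do not prove Conjecture \ref{conj} for $s\ge2$ and $n\ge2$. Its validity for all $s$ would imply $\varepsilon(L;x)\ge1$; see Remark \ref{limit}.

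As in \cite{PS,Dut}, both theorems are deduced from a statement about adjoint bundles.

\begin{proposition}\label{key}
Let $f\colon Y\to X$ be a surjective morphism of smooth projective varieties with $\dim X=n$, and let $L$ be a nef and big divisor on $X$. Let $\Delta$ be a $\Q$-divisor on $Y$ with simple normal crossing (snc) support and coefficients in $[0,1]$. Let $P\sim_\Q K_Y+\Delta+f^*M$ be Cartier, where $M$ is a $\Q$-divisor with $M-N_sL$ big. Then $f_*\OO_Y(P)$ separates $s$-jets at each point of a dense open set $U$. If $s\ge1$, one can choose $U$ so that any two distinct points of $U$ are separated as well.
\end{proposition}

\begin{remark}
We first attach a valuation to a very general point by minimising an exponential sum over bases. The idea of this functional, and the Brunn--Minkowski argument showing that the centre is a point, come from \cite{OAI}. We prove the version we need in full. The summation formula serves as a convexity statement, as in \cite{XZ}.

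The new step is Proposition \ref{structure}. Differentiating with respect to the point, in the spirit of \cite{EKL}, we show that the valuation is monomial and that the initial forms of sections are preserved by a frame of vector fields. On the resulting affine space, tangent vectors can be traded for pairs of points. Pairs of points are handled by bases adapted to two filtrations, a device familiar from \cite{AZ}. We return to $X$, and pass to direct images, through the Frobenius jets of \cite{MS,Mur}.
\end{remark}

\subsection{Technical background}\label{tech}

In this section $X$ is smooth and projective of dimension $n$, and $L$ is an ample $\Q$-divisor such that
\begin{equation}\label{deg}
L^d\cdot Z\ge1
\end{equation}
for every subvariety $Z$ of dimension $d\ge1$ that is not contained in a fixed proper closed subset. Valuations are quasi-monomial, centres are closed subvarieties, and $A(v)$ denotes the log discrepancy \cite{JM}.

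\begin{lemma}\label{count}
There are a very ample divisor $H=eL$ and a number $0<\rho\le e$, with $\rho/e$ as close to $1$ as desired, that have the following property. Let $Z$ be as in \eqref{deg}, with local coordinates at a smooth point. Let $\Gamma\subset\mathbb N^d$ be the set of least exponents, for the degree-lexicographic order, of the nonzero restrictions to $Z$ of sections of $H$. If $S_0,\dots,S_a\subset\mathbb N^d$ are finite sets with $S_b+\Gamma\subset S_{b+1}$, then
\[\sum_{\alpha\in S_a}\Big(|\alpha|+\frac d2\Big)\ge d\rho\sum_{b<a}|S_b|.\]
\end{lemma}

\begin{proof}
Let $H_0=e_0L$ be very ample. Take $H=(j+n)H_0$ and $\rho=e_0(j-e_0^n)$ with $j\gg0$. The homogeneous coordinate ring of $(Z,H_0)$ has rank at least $e_0^d$ over a linear Noether normalisation, and a general linear form is a primitive element. Its part of degree $j$ therefore has dimension at least $\sum_{i<e_0^d}\binom{j-i+d}d\ge\rho^d/d!$. Sections of $H_0$ realise the exponent $0$ and all unit vectors. Hence $\Gamma\supset\Gamma'+\{0,1\}^d$ for a set $\Gamma'$ with $|\Gamma'|\ge\rho^d/d!$.

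Put $r_b=(d!\,|S_b|)^{1/d}$. The Brunn--Minkowski inequality for $S_b+[0,1]^d$ and $\Gamma'+[0,1]^d$ gives $r_{b+1}\ge r_b+\rho$ whenever $r_b>0$. Thus
\[\rho\sum_{b<a}|S_b|\le\int_0^{r_a}\frac{r^d}{d!}\,dr=\frac{r_a^{d+1}}{(d+1)!}.\]
The left side of the asserted inequality is the integral of $u_1+\dots+u_d$ over $S_a+[0,1]^d$. It is at least the integral over the standard simplex of the same volume, which is $d\,r_a^{d+1}/(d+1)!$.
\end{proof}

Fix a real number $c>n+1$. Choose $H,e,\rho$ as in the lemma, and numbers $0<\lambda<\rho$ and $\nu>n+1$, so that $e\nu/\lambda<c$. Fix a nonzero section $h$ of $H$ and put $B_a=h^{-a}H^0(X,aH)\subset\CC(X)$. Let $\KK\subset\CC$ be a countable algebraically closed field over which all the data are defined. A point of $X(\CC)$ is \emph{generic} if it lies on no proper subvariety defined over $\KK$. Any two generic points are conjugate under $\operatorname{Aut}(\CC/\KK)$, and this group preserves each $B_a$.

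Given $T$, a \emph{basis} will mean a family $(g_j)$ that is the disjoint union of bases of $B_0,\dots,B_T$. We write $a_j=a$ if $g_j$ is listed in the basis of $B_a$, and $a_j'$ for the least $a$ with $g_j\in B_a$. A basis is \emph{adapted} to a valuation $v$ if each subspace $\{g\in B_a: v(g)\ge\mu\}$ is spanned by some of the $g_j$ with $a_j=a$.

\begin{proposition}\label{valuation}
Let $x$ be generic. There are an integer $T$, a divisorial valuation $v=\ord_E$ with centre $\{x\}$, and positive real numbers $c(a,\mu)$, strictly decreasing in $\mu\in v(B_a\setminus0)$, with the following properties. For every adapted basis, put $c_j=c(a_j,v(g_j))$ and $D=\sum c_j\dv(g_j)$. Then:
\begin{enumerate}
\item $(X,D)$ is log canonical at $x$, and $v(D)=A(v)$;
\item $e\sum c_ja_j<c$, and for a suitable adapted basis also $e\sum c_ja'_j<c-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{Step 1: The functional.}
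Consider triples consisting of a real number $m>0$, a possibly trivial valuation $v$ whose centre contains $x$, and a basis. Put $q=\exp(-\lambda/m)$ and
\[\Pi_a=\sum_{a_j=a}\exp(-v(g_j)/m),\qquad \Pi=\sum_{a\le T}q^a\Pi_a\ge1,\qquad \Phi=A(v)+\log\Pi-\nu\log m.\]
For fixed $m$ and $v$, the bases that minimise $\Phi$ are exactly the adapted ones.

Since $\lambda<\rho$, there is $m_0>0$ with $\rho q/(1-q)>m+1$ for $m\ge m_0$. Since $\sum_{a\ge0}q^a\dim B_a=O(m^{n+1})$, there is $m_1>m_0$ at which this sum is less than $(m_1/m_0)^\nu$. We restrict $m$ to $[m_0,m_1]$. The quantity
\[\Lambda:=\frac1\Pi\sum_{a\le T}q^a\sum_{b<a}\Pi_b\ \ge\ \frac q{1-q}\Big(1-q^T\sum_{b\le T}\dim B_b\Big)\]
then satisfies
\begin{equation}\label{Lambda}
\rho\Lambda>m+\tfrac12
\end{equation}
for all triples, once $T$ is large. Fix such a $T$.

The infimum of $\Phi$ is attained. Indeed, for a given basis take a log resolution of the $\dv(g_j)$ and of $\m_x$. Retracting $v$ to a monomial valuation on it keeps the $v(g_j)$, does not increase $A(v)$, and can only enlarge the centre. On each cone of monomial valuations $\Phi$ is continuous, and it tends to infinity with $A(v)$. Finally, generic simultaneous resolution and Noetherian induction on the variety of bases show that finitely many collections of cones, discrepancies and orders account for all bases.

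By conjugation, the minimum has the same value at all generic points. Take a minimising triple, with $v$ monomial on a resolution $X'$ as above. Comparison with the trivial valuation at $m_1$ shows that $m>m_0$.

\step{Step 2: The centre is a point.}
Let $Z'\subset X'$ and $Z\subset X$ be the centres of $v$, and suppose that $d=\dim Z>0$. A very general point $z'\in Z'$ maps to a smooth point $z$ of $Z$ that is generic in $X$. Choose coordinates $(y,u,t)$ at $z'$ as follows. The $y_i$ define the snc components through $Z'$, and $v$ has positive weights $\xi_i$ on them. The functions $u_1,\dots,u_d$ are pulled back from $X$ and restrict to coordinates on $Z$.

Order the monomials $y^\beta u^\alpha t^\gamma$ by $\xi\cdot\beta$, then by $|\alpha|$, then lexicographically. Choose in each $B_a$ a basis with distinct least exponents $(\beta_j,\alpha_j,\gamma_j)$. The resulting basis is adapted to $v$, so it still gives the minimum.

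An element of $B_1$ whose restriction to $Z$ has least exponent $\alpha$ has least exponent $(0,\alpha,0)$ at $z'$. So for each fixed $(\beta,\gamma)$, Lemma \ref{count} applies to the sets $S_a=\{\alpha_j: a_j=a,\ \beta_j=\beta,\ \gamma_j=\gamma\}$. Sum the resulting inequalities with weights $q^a\exp(-\xi\cdot\beta/m)/\Pi$, and put
\[c_j=\frac{q^{a_j}\exp(-v(g_j)/m)}{m\Pi}.\]
We get $m\sum c_j|\alpha_j|+d/2\ge d\rho\Lambda$. By \eqref{Lambda}, $\sum c_j|\alpha_j|>d$.

Let $v_\epsilon$ be monomial with weights $\xi$ on $y$, $\epsilon$ on $u$ and $0$ on $t$. Its centre contains $z$, and $A(v_\epsilon)=A(v)+\epsilon d$. For small $\epsilon>0$ we have $v_\epsilon(g_j)=v(g_j)+\epsilon|\alpha_j|$. The derivative of $\Phi$ at $\epsilon=0$ is thus $d-\sum c_j|\alpha_j|<0$. This makes the minimum at $z$ smaller than the minimum at $x$, a contradiction.

\step{Step 3: First order conditions.}
Take any adapted basis, with $c_j$ as above. Rescaling $v$ gives $A(v)=v(D)$. Since $m>m_0$,\[0\ge m\,\frac{\partial\Phi}{\partial m}=\sum c_j\big(\lambda a_j+v(g_j)\big)-\nu,\]
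so $e\sum c_ja_j<c$. We may choose the adapted bases of the $B_a$ to be nested. For this choice $\sum c_j(a_j-a_j')=\Lambda/m>1/e$. This proves (ii).

To prove log canonicity, let $u$ be a divisorial valuation whose centre contains $x$. Let $\epsilon>0$ and $\alpha=A(v)+\epsilon A(u)$. Choose rational numbers $0\le\mu_j\le v(g_j)+\epsilon u(g_j)$, not all zero. For $r$ sufficiently divisible, let $\mathfrak a$ be the sum of the ideals $\mathfrak a_j=(g_j^{r/\mu_j})$ with $\mu_j>0$. The summation formula \cite{Tak,JoM} states that
\[\J(\mathfrak a^{\alpha/r})=\sum_{\sum t_j=\alpha/r}\J\Big(\prod\mathfrak a_j^{t_j}\Big).\]
Each divisor $D'=\sum t_j(r/\mu_j)\dv(g_j)$ occurring on the right has $v(D')+\epsilon u(D')\ge\alpha$, so it is not klt at $x$. Hence $\mathfrak a^{\alpha/r}$ is not klt at $x$. There is thus a valuation $v'$, with centre containing $x$, such that $A(v')\le\alpha$ and $v'(g_j)\ge\mu_j$ for all $j$. Compare $v'$ with $v$, and let the $\mu_j$ tend to their upper bounds:
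\[\epsilon A(u)+\log\sum mc_j\exp(-\epsilon u(g_j)/m)\ge0.\]
Differentiating at $\epsilon=0$ gives $A(u)\ge u(D)$.

\step{Step 4: Rational weights.}
Replace $\xi$ by a nearby rational vector in the smallest rational subspace containing $\xi$. Only finitely many exponents $\beta$ are relevant for $B_T$, so all equalities and inequalities between values of elements of $B_T$ are preserved. The adapted bases are therefore unchanged, and we keep the coefficients $c_j$. For the basis resolved by $X'$, the function $u\mapsto A(u)-u(D)$ is linear and nonnegative on the cone of $Z'$. It vanishes at the interior point $\xi$, hence on the whole cone. Rescaling the new valuation finishes the proof.
\end{proof}

We keep $x,v,T$ and the numbers $c(a,\mu)$, and write $A=A(v)$. Let $\gr_v\OO_x$ be the associated graded domain, $\bar g$ the initial form of $g$, and $\bar B_a$ the span of the initial forms of elements of $B_a$. Homogeneous bases of the $\bar B_a$ lift to adapted bases. Fix $\gamma>0$ with $c(a,\mu)-c(a,\mu')\ge\gamma$ whenever $\mu<\mu'$.

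The following construction will be used twice, once in large characteristic. Let $\theta$ be a homogeneous operator of negative degree that preserves each $\bar B_a$. Split each $\bar B_a$ into graded Jordan blocks. Identify a block of size $r+1$ with the polynomials of degree at most $r$ in a variable $\zeta$, in such a way that $\theta=d/d\zeta$ and the powers of $\zeta$ are homogeneous. This gives a homogeneous basis $\bar g_j=\zeta^{i_j}$, where $0\le i_j\le r_j$. With a new variable $\tau$, put
\begin{equation}\label{string}
\bar G_j=\zeta^{i_j}(1-\zeta/\tau)^{r_j-i_j},\qquad\text{so that}\qquad
\exp(\tau\theta)\bar G_j=(\zeta+\tau)^{i_j}(-\zeta/\tau)^{r_j-i_j}.
\end{equation}
Pairing the indices $i$ and $r-i$ in each block, we find
\begin{equation}\label{gap}
\sum c_j(r_j-2i_j)\ge\gamma\qquad\text{if }\theta\bar B_T\ne0.
\end{equation}

\begin{proposition}\label{structure}
There are local coordinates $z_1,\dots,z_n\in\bigcup_aB_a$ at $x$ in which $v$ is monomial, with positive integer weights $w_i$. Thus $A=\sum w_i$ and $\gr_v\OO_x=\CC[z]$. Moreover:
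\begin{enumerate}
\item each $\bar B_a$ is preserved by vector fields
\[\theta_i=\partial_i+\sum_{w_j>w_i}p_{ij}\,\partial_j\qquad(1\le i\le n),\]
where $p_{ij}$ is homogeneous of weight $w_j-w_i$;
\item no nonzero $\CC$-linear combination of fields $\theta_i$ with equal $w_i$ annihilates $\bar B_T$;
\item for every homogeneous basis, $(\Af^n,\sum c_j\dv(\bar g_j))$ is log canonical at the origin.
\end{enumerate}
\end{proposition}

\begin{proof}
A derivation $\delta$ of $\CC$ over $\KK$ acts on $\OO_X$ through the coefficients, and it preserves each $B_a$. It determines a tangent vector at $x$, namely $g\mapsto(\delta g)(x)$ for $g\in\m_x$. Every tangent vector arises in this way, because a transcendence basis of $\KK(X)$ takes algebraically independent values at $x$. Put
\[w(\delta)=\sup_{0\ne g\in\OO_x}\big(v(g)-v(\delta g)\big).\]
This is finite, since the valuation ring of $v$ is a discrete valuation ring essentially of finite type over $\CC$. If $w=w(\delta)>0$, then $\delta$ induces a nonzero $\CC$-linear derivation $\theta$ of $\gr_v\OO_x$ of degree $-w$. In the first two steps we fix such a $\delta$.

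For rational $b>0$ define $v_b(\sum g_k\tau^k)=\min_k(v(g_k)+kb)$. This is a divisorial valuation centred at $(x,0)\in X\times\Af^1$, with log discrepancy $A+b$. The map $\exp(\tau\delta)$ is a ring automorphism of the completed local ring at $(x,0)$, and it fixes $\tau$. Divisorial valuations centred at a point, and their log discrepancies, depend only on the completed local ring as an abstract ring \cite[\S5]{JM}. Hence
\[u=v_b\circ\exp(\tau\delta)\]
is divisorial, with $u(\tau)=b$ and $A(u)=A+b$. Take $b=w-\epsilon$. If $G\in\OO_x[\tau^{\pm1}]$ has $v_w$-initial form $\bar G$, then $\exp(\tau\delta)G$ has initial form $\exp(\tau\theta)\bar G$. So for any finite set of nonzero $G$, and small $\epsilon>0$,
\begin{equation}\label{uG}
u(G)=v_w(G)-\epsilon\deg_\tau\big(\exp(\tau\theta)\bar G\big).
\end{equation}
Below, $U$ is an affine neighbourhood of $x$ on which $h$ does not vanish and the relevant divisor $D$ is log canonical.

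\step{Step 1: We have $\theta\bar B_T\ne0$.}
Otherwise $u(g_j)=v(g_j)$ for an adapted basis, by \eqref{uG}. Then $u$ is a log canonical place of $(U\times\Af^1,D\times\Af^1+U\times0)$. Such places are monomial on the product of $\Af^1$ with a log resolution of $(U,D)$, so $u$ is invariant under $\tau\mapsto2\tau$. As $\theta$ is nonzero and locally nilpotent, there is $g\in\OO_x$ with $\theta\bar g\ne0=\theta^2\bar g$. By \eqref{uG},
\[u(g-\tau\,\delta g)=v(g),\qquad u(g-2\tau\,\delta g)=v(g)-\epsilon,\]
a contradiction.

\step{Step 2: Some $g\in\OO_x$ has $v(g)\ge w$ and $(\delta g)(x)\ne0$.}
Lift the Jordan basis $(\bar g_j)$ of $\theta$ to an adapted basis $(g_j)$. The same linear combinations as in \eqref{string} define $G_j\in B_{a_j}[\tau^{-1}]$, with $G_j=g_j$ at $\tau=\infty$. We have $v_w(G_j)=v(g_j)$ and $u(G_j)=v(g_j)+\epsilon(r_j-2i_j)$. By Step 1 and \eqref{gap},
\begin{equation}\label{two}
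\sum c_jv_w(G_j)=A,\qquad\sum c_ju(G_j)\ge A+\epsilon\gamma.
\end{equation}
Let $U_0$ and $U_\infty$ be the fibres of $U\times\PP^1$ over $\tau=0$ and $\tau=\infty$. For $0<\eta\ll\epsilon$ put
\[\Theta=(1-\eta)\Big(\sum c_j\dv(G_j)+U_0\Big).\]
This $\mathbb R$-divisor is effective away from $U_0$, and $\J(\Theta)$ is a fractional ideal. The restriction $\Theta|_{U_\infty}=(1-\eta)D$ is klt, so $\J(\Theta)$ is trivial near $U_\infty$ by the restriction theorem. The divisor $-U_\infty-K_{U\times\PP^1}-\Theta$ is numerically $\eta U_0$ over $U$, so Nadel vanishing gives $H^1(\J(\Theta)(-U_\infty))=0$. Hence there is a section
\[\sigma=1+\sum_{k\ge1}\sigma_k\tau^{-k}\in H^0(U\times\PP^1,\J(\Theta)),\qquad\sigma_k\in\OO(U).\]
By \eqref{two} and the definition of the multiplier ideal,
\[v_w(\sigma)>-\eta(A+w),\qquad u(\sigma)>(1-\eta)\epsilon\gamma-\eta(A+b)>0.\]
The first inequality gives $v(\sigma_k)\ge kw$, since $v_w$ takes integer values. The second shows that the coefficient of $\tau^0$ in $\exp(\tau\delta)\sigma$ vanishes at $x$. That coefficient is $1+\sum\delta^k\sigma_k/k!$. So $(\delta^k\sigma_k)(x)\ne0$ for some $k\ge1$, and we take $g=\delta^{k-1}\sigma_k$.

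\step{Step 3: Coordinates.}
The ideals $\{v\ge\mu\}$, $\mu\ge1$, induce a filtration of $\m_x/\m_x^2$. It is eventually zero, because the numbers $w(\delta)$ are finite. Choose coordinates $z_i\in\bigcup B_a$, with $v(z_i)=w_i$, such that the image of $\{v\ge\mu\}$ is spanned by the $z_i$ with $w_i\ge\mu$. Choose derivations $\delta_i$ inducing the dual basis of the tangent space. Clearly $w(\delta_i)\ge w_i$, and Step 2 gives the reverse inequality.

Let $\theta_i$ be the induced derivations, of degree $-w_i$. By degree, the matrix $(\theta_i\bar z_j)$ is unipotent triangular. Applying the $\theta_i$ to a relation of least degree shows that the $\bar z_j$ are algebraically independent. Taylor expansion now shows that $v$ is monomial in the $z_j$. This gives (i). Statement (ii) is Step 1, applied to linear combinations of the $\delta_i$.

For (iii), lift the basis to an adapted one. The pair $(U\times\Af^1,D\times\Af^1+U_0)$ is log canonical. Pull it back to the weighted blow-up chart $(z_i,\tau)\mapsto(\tau^{w_i}z_i,\tau)$. Since $v(D)=\sum w_i$, the crepant boundary is
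\[\{\tau=0\}+\sum c_j\dv\big(\tau^{-v(g_j)}g_j(\tau^{w_1}z_1,\dots,\tau^{w_n}z_n)\big).\]
Adjunction to $\{\tau=0\}$ proves (iii).
\end{proof}

We now reduce modulo $p$. A statement holds \emph{for general reductions} if the data have models over a finitely generated subring $R\subset\CC$ such that it holds after every base change $R\to\Bbbk=\overline{\mathbb F}_p$. Enlarging $R$, we may combine finitely many such statements, and may take $p$ as large as we like. We keep the same names for the reduced objects.

We use the theorem of Hara and Yoshida \cite[Theorem 6.8]{HY} that a multiplier ideal with rational exponent reduces to the test ideal. It has the following consequence. If $b_j\in\Q_{>0}$ and $\sum b_j\dv(g_j)$ is klt at a smooth point with maximal ideal $\m$, then for general reductions
\begin{equation}\label{HY}
\prod g_j^{\lfloor b_jp\rfloor}\notin\m^{[p]}.
\end{equation}
Indeed, otherwise $\prod g_j^{\lceil b_jp^r\rceil}\in\m^{[p^r]}$ for all $r\ge1$, and the test ideal lies in $\m$.

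Put $t_s=N_s+(\lfloor s/2\rfloor+1)(c-n-1)$. Thus $t_0=c-1$, $t_1=c$ and $t_{s+2}=t_s+c$.

\begin{proposition}\label{frob}
Fix $s\ge0$ and distinct generic points $x,y$. For general reductions:
\begin{enumerate}
\item the map $B_a\to\OO_x/(\m_x^{s+1})^{[p]}$ is onto for $a\ge t_sp/e$;
\item for $a\ge cp/e$, some element of $B_a\cap\m_y^{[p]}$ spans the socle of $\OO_x/\m_x^{[p]}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a_*$ be such that all $z_i$ lie in $B_{a_*}$. Choose $0<\eta<\gamma/2$ so small that both inequalities of Proposition \ref{valuation}(ii) survive the addition of $e(a_*+1)\eta$ on the left. Choose rational numbers $0<b(a,\mu)<c(a,\mu)$, with corresponding coefficients $b_j$, such that
\[\sum b_jv(g_j)>A-\eta,\qquad b(a,\mu)-b(a,\mu')\ge\gamma/2\quad\text{for }\mu<\mu'.\]
Put $n_j=\lfloor b_jp\rfloor$ and $\m=(z_1,\dots,z_n)\subset\Bbbk[z]$.

\step{Step 1: Uniformity in the basis.}
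We claim that for general reductions, $\prod\bar g_j^{n_j}\notin\m^{[p]}$ for \emph{every} homogeneous basis over $\Bbbk$. Let $\mathcal B_R$ be the $R$-scheme of homogeneous bases. Each point of its generic fibre lies under a complex point. Apply Proposition \ref{structure}(iii) and \eqref{HY} to that complex point. We obtain a ring $R'\supset R$ and a morphism $\operatorname{Spec}R'\to\mathcal B_R$. Its image is constructible, contains the given point, and has only $\Bbbk$-points with the desired property. The constructible topology is compact, so finitely many such images cover the generic fibre. After inverting an element of $R$ they cover $\mathcal B_R$.

We may also assume that parts (i) and (ii) of Proposition \ref{structure} persist over $\Bbbk$. The same goes for the additive group actions $\exp(\tau\theta)$ on $\Bbbk[z]$, where $\theta$ is a linear combination of fields $\theta_i$ with equal $w_i$. These actions are triangular, so they preserve $dz_1\wedge\dots\wedge dz_n$.

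\step{Step 2: First jets on affine space.}
Let $W\subset\Bbbk[z]$ be the span of the products $z^\beta q_1\cdots q_r$ in which $z^\beta$ has weight at most $\eta p$, and $q_i\in\bar B_{a(i)}$ with $a(i)\le T$ and $\sum a(i)\le p\sum c_ja_j$. The space $W$ is graded, and it is stable under the $\theta_i$ and the actions above.

Let $\Car$ be the Cartier operator on top forms, which we identify with functions. It is the $p^{-1}$-linear map that sends $z^{p\alpha}(z_1\cdots z_n)^{p-1}$ to $z^\alpha$ and all other monomials to $0$. It commutes with volume preserving automorphisms. Thus $V=\Car(W)$ is graded and stable under each $\exp(\tau\theta)$. The weights occurring in $V$ are bounded independently of $p$.

We claim that $V\to\Bbbk[z]/\m^2$ is onto. For any homogeneous basis, Step 1 gives a monomial $z^\beta$ such that $(z_1\cdots z_n)^{p-1}$ occurs in the homogeneous polynomial $z^\beta\prod\bar g_j^{n_j}$. The weight of $z^\beta$ is $(p-1)A-\sum n_jv(g_j)\le\eta p$. Hence $1\in V$.

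If the claim fails, then by the grading there is a nonzero combination $\theta$ of fields $\theta_i$, of common degree $-w$, with $(\theta g)(0)=0$ for all $g\in V$. For $g\in V$, the polynomial $\tau\mapsto(\exp(\tau\theta)g)(0)$ then has zero derivative. Its degree is less than $p$, so it is constant.

Take the Jordan basis of $\theta$, the corresponding monomial $z^\beta$, and
\[\Sigma=z^\beta\prod\big(\bar G_j|_{\tau=1}\big)^{n_j}\in W.\]
The part of $\Sigma$ of lowest weight is $z^\beta\prod\bar g_j^{n_j}$, so $\Car(\Sigma)(0)\ne0$. On the other hand, use \eqref{string} and the analogue of \eqref{gap} for the $b_j$. Every monomial of $\exp(\theta)\Sigma$ has weight at least
\[\sum n_j\big(v(g_j)+w(r_j-2i_j)\big)\ge p(A-\eta+\gamma/2)-O(1)>(p-1)A.\]
Hence $(\exp(\theta)\Car(\Sigma))(0)=0$. This contradiction proves the claim.

\step{Step 3: Back to $X$.}
Let $Q=\Bbbk[z]/(\m^2)^{[p]}$. The fields $\theta_i$ are divergence free and form a frame, so $\sum\theta_iQ=\sum\partial_iQ$. This subspace is the kernel of $\Car\colon Q\to\Bbbk[z]/\m^2$. By Step 2, $Q=W+\sum\theta_iQ$. The $\theta_i$ preserve $W$ and lower weights, so iteration shows that $W\to Q$ is onto.

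Every homogeneous element of $W$ is the initial form of an element of $B_a$, where $a=\lfloor p(\sum c_ja_j+a_*\eta)\rfloor$. Descending induction on the weight shows that $B_a\to\OO_x/(\m_x^2)^{[p]}$ is onto. This is (i) for $s=1$.

For $s=0$, use the special basis in Proposition \ref{valuation}(ii), and define $W$ with $\sum c_ja_j'$ in place of $\sum c_ja_j$. We still have $1\in V$, and the last two paragraphs apply with $\m$ in place of $\m^2$. In both cases we have obtained (i) with a constant strictly smaller than $t_s$.

Let $I=\m_x^{[p]}$, so that $I^r=(\m_x^r)^{[p]}$. Suppose that $B_a\to\OO_X/I^2$ is onto. By Serre vanishing, which is uniform over $R$, the sheaf $I^2((a+1)H)$ is $0$-regular when $a$ is large. It is therefore globally generated. Suppose also that $B_{a'}\to\OO_X/I^i$ is onto. The filtration
\[\OO_X\supset I^2\supset\dots\supset I^{2j}\supset I^{2j+i}\]
then shows that $B_{j(a+1)+a'}\to\OO_X/I^{2j+i}$ is onto. Taking $j=\lfloor s/2\rfloor$ and $i=s+1-2j\in\{1,2\}$ proves (i).

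\step{Step 4: Two points.}
Let $v'$ be a conjugate of $v$ centred at $y$. Over $\CC$, choose a basis adapted to both $v$ and $v'$. On the basis of each $B_a$ the two valuations take the same values, with the same multiplicities. Since $b(a,\mu)$ decreases in $\mu$, rearrangement gives
\[\sum b_jv'(g_j)\ge\sum b_jv(g_j)>A-\eta.\]
By \eqref{HY}, $\prod g_j^{n_j}\notin\m_x^{[p]}$. Multiply it by a monomial $z^\beta$ that is maximal subject to the product staying outside $\m_x^{[p]}$. The product spans the socle at $x$, and $z^\beta$ has weight at most $\eta p$. Multiply further by $g^{\lceil\eta p\rceil}$, where $g\in B_1$ vanishes at $y$ but not at $x$. In the coordinates of $v'$, all monomials of the result have weight greater than $(p-1)A$. So the result lies in $\m_y^{[p]}$, which proves (ii).
\end{proof}

The last lemma carries Frobenius jets over to direct images. Here $F$ is the absolute Frobenius. The use of de Rham cohomology avoids any ordinarity assumption on the fibres.

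\begin{lemma}\label{cartier}
Let $f\colon Y\to X$ and $\Delta$ be as in Proposition \ref{key}. Let $P\sim_\Q K_Y+\Delta+f^*M$ be Cartier, with $M$ any $\Q$-divisor, and put $\F=f_*\OO_Y(P)$. For sufficiently divisible $r$ there are a coherent sheaf $\G$ and a dense open set $U\subset X$ with the following property. For general reductions there is an $\OO_X$-linear map
\[\psi\colon F_*\G'\to\F,\qquad\G'=\G\otimes\OO_X(\lfloor p/r\rfloor rM),\]
such that $\psi(\sigma\G'_x)=\F_x$ for all $x\in U$ and all $\sigma\in\OO_x\setminus\m_x^{[p]}$.
\end{lemma}

\begin{proof}
\step{Step 1: The case $P=K_Y+\Delta$, with $\Delta$ reduced.}
Let $\dim Y=n+d$, and let $K^\bullet\subset\Omega_Y^\bullet(\log\Delta)$ be the image of $f^*\omega_X\otimes\Omega_Y^{\bullet-n}(\log\Delta)$. This is a subcomplex with $f^{-1}\OO_X$-linear differential. So $\G=\mathbf R^{n+d}f_*K^\bullet$ is coherent, and its formation commutes with general reduction. The Cartier operator gives a map of complexes $F_*K^\bullet\to\omega_Y(\Delta)[-n-d]$, and hence a map $\psi\colon F_*\G\to\F$.

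Choose $U$ such that $(Y,\Delta)$ is relatively snc over $U$, with locally free logarithmic Hodge and de Rham sheaves. Over $U$ we have $\G=\omega_X\otimes\mathcal H$ and $\F=\omega_X\otimes\mathcal E$, where
\[\mathcal H=\mathbf R^df_*\Omega^\bullet_{Y/X}(\log\Delta),\qquad\mathcal E=f_*\omega_{Y/X}(\Delta).\]
The Cartier operator of $Y$ is the relative Cartier operator followed by that of $X$. Thus $\psi$ factors over $U$ as
\[F_*(\omega_X\otimes\mathcal H)\longrightarrow F_*(\omega_X\otimes F^*\mathcal E)\xrightarrow{\ \Car\otimes1\ }\omega_X\otimes\mathcal E.\]
Here $\mathcal H\to F^*\mathcal E$ is the edge map of the conjugate spectral sequence \cite[\S2]{Kat}
\[E_2^{a,b}=F^*R^af_*\Omega^b_{Y/X}(\log\Delta)\Longrightarrow\mathbf R^{a+b}f_*\Omega^\bullet_{Y/X}(\log\Delta).\]
For general reductions these sheaves are locally free, of the same ranks as over $\CC$. The two sides have equal total rank by \cite[Corollaire 3.2.13]{Del}. So the differentials vanish generically, hence everywhere on $U$, and the edge map is onto. The assertion follows because $\Car(\sigma\omega_{X,x})=\omega_{X,x}$ for $\sigma\notin\m_x^{[p]}$.

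\step{Step 2: The general case.}
Take a Bloch--Gieseker cover $\pi\colon X_1\to X$, finite with $X_1$ smooth, such that $\pi^*M\sim_\Q M_1$ for a Cartier divisor $M_1$ \cite[Theorem 4.1.10]{Laz}. Take a dominant component of $Y\times_XX_1$, extract a root of a rational function, and resolve. This gives a smooth projective $Y_1$, a generically finite map $g\colon Y_1\to Y$ and a map $f_1\colon Y_1\to X_1$ such that $g^*\Delta$ is integral with snc support and
\[g^*P\sim g^*K_Y+g^*\Delta+f_1^*M_1.\]
Put $\Delta_1=(g^*\lfloor\Delta\rfloor)_{\mathrm{red}}$. The logarithmic ramification formula gives $K_{Y_1/Y}+(g^*\Delta)_{\mathrm{red}}\ge g^*\lceil\Delta\rceil$. On the components of $g^*\Delta$ outside $\Delta_1$, the coefficients of $g^*\lceil\Delta\rceil$ exceed those of $g^*\Delta$ by at least $1$. Hence
\[0\le K_{Y_1/Y}+\Delta_1-g^*\Delta\le K_{Y_1/Y}.\]
The trace of $g$ therefore makes $\F$ a direct summand of $\pi_*\F_1$, where $\F_1=f_{1*}\omega_{Y_1}(\Delta_1)\otimes\OO(M_1)$.

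Step 1 gives a map $F_*(\G_1(pM_1))\to\F_1$. Push it forward by $\pi$ and project to $\F$. If $rM$ is Cartier and $rM_1\sim\pi^*(rM)$, we may take $\G=\bigoplus_{0\le i<r}\pi_*(\G_1(iM_1))$, with $\psi$ equal to zero on the summands with $i\not\equiv p\pmod r$. The required surjectivity holds on any $U$ over which $\pi$ is \'etale and Step 1 applies.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Proposition \ref{key}]
By Kodaira's lemma and the integrality of intersection numbers, $L$ satisfies \eqref{deg}. Adding a small ample $\Q$-divisor to $L$ preserves \eqref{deg} and the bigness of $M-N_sL$. We may thus assume that we are in the setting of \S\ref{tech}. Choose $c>n+1$ and a rational number $t>t_s$ with $M-tL$ big, and let $H=eL$ be as in that section.

For sufficiently divisible $r$, write $rM\sim E+(rt/e)H$ with $E$ effective. Let $\F,\G,U$ be as in Lemma \ref{cartier}, and choose $b$ such that $\G(bH)$ is globally generated. Enlarge $\KK$ so that all of this is defined over it. A generic point $x$ then lies in $U\setminus E$.

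Take a general reduction, and put $a=\lfloor p/r\rfloor rt/e-b$. For large $p$ we have $a\ge t_sp/e$. Multiplication by the section defining $\lfloor p/r\rfloor E$ gives a map
\[H^0(\G(bH))\otimes H^0(aH)\longrightarrow H^0(\G').\]
By Proposition \ref{frob}(i), its image maps onto
\[\G'/(\m_x^{s+1})^{[p]}\G'=F_*\G'/\m_x^{s+1}F_*\G'.\]
Applying $\psi$, we see that the reduction of $\F$ separates $s$-jets at $x$.

Suppose that $s\ge1$, so that $t_s\ge c$, and let $y\ne x$ be generic. Let $\sigma\in H^0(aH)$ be given by Proposition \ref{frob}(ii). The sections $\psi(\sigma\chi)$, for $\chi\in H^0(\G(bH))$, vanish at $y$. Since $\m_x\sigma\subset\m_x^{[p]}$, the value of $\psi(\sigma\chi)$ at $x$ depends only on $\chi(x)$. By Lemma \ref{cartier} these sections generate $\F$ at $x$. Exchanging $x$ and $y$, we find that $H^0(\F)\to\F/\m_x\m_y\F$ is onto.

By generic base change, these evaluation maps are the reductions of the corresponding maps over $\CC$. So the complex ones are onto as well.

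Shrink $U$ so that $\F|_U$ is locally free. The points at which $s$-jets are not separated form a proper closed subset of $U$. The pairs of distinct points that are not separated form a constructible subset of $U\times U$, defined over $\KK$. When $s\ge1$ it contains no pair of generic points, so none of its components dominates both factors. Shrinking $U$ again removes both loci.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
We follow the reduction used in \cite{PS,Dut}. We may assume that $f_*\OO_Y(P)\ne0$. Resolve $X$, and take a log resolution $\mu\colon Y'\to Y$ that maps to the resolution of $X$. Write $K_{Y'}+\Delta'=\mu^*(K_Y+\Delta)+Q$, with $\Delta'$ and $Q$ effective and without common components. Replacing $P$ by $\mu^*P+kQ$ changes neither the global sections of the twisted direct images nor the sheaves over a dense open set.

We may thus assume that $X$ and $Y$ are smooth. In the same way we may assume that the image of $f^*f_*\OO_Y(P)\to\OO_Y(P)$ is $\OO_Y(P-E)$, where $\Delta+E$ has snc support.

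Since $L$ is big, there is a least integer $m\ge0$ such that $f_*\OO_Y(P)\otimes L^{\otimes m}$ is generically generated. Let $G$ be a general member of $|P-E+mf^*L|$. Put
\[\Theta=\Delta+\frac{k-1}k(E+G),\qquad M=\Big(l-\frac{k-1}km\Big)L.\]
Then $P+lf^*L\sim_\Q K_Y+\Theta+f^*M$. By Bertini's theorem there is a dense open set $U\subset X$ over which $G$ is smooth, $G$ shares no component with $\Delta+E$, and $\Theta$ has snc support. Take a log resolution $\mu\colon Y'\to Y$ of $\Theta$ that is an isomorphism over $U$. Replacing $P$ by $\mu^*P+K_{Y'/Y}$ and $\Theta$ by $\mu^*\Theta$, we may assume that $\Theta$ has snc support everywhere.

Let $E'$ be the least effective integral divisor such that $\Theta-E'$ has coefficients in $[0,1]$. Over $U$ we have $E'\le E$, because the coefficients of $\Delta$ are at most $1$. Hence the inclusion $f_*\OO_Y(P-E')\subset f_*\OO_Y(P)$ is an equality over $U$. Apply Proposition \ref{key} to
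\[P-E'+lf^*L\sim_\Q K_Y+(\Theta-E')+f^*M.\]
Its conclusions then hold for $f_*\OO_Y(P)\otimes L^{\otimes l}$ as soon as
\begin{equation}\label{final}
l-\frac{k-1}km>N_s.
\end{equation}

If $m>k(n+1)$, then \eqref{final} holds for $s=0$ and $l=m-1$, against the choice of $m$. So $m\le k(n+1)$, and \eqref{final} holds for
\[l\ge(k-1)(n+1)+N_s+1=k(n+1)+s+\lfloor s/2\rfloor(n-1).\]
This is Theorem \ref{A}. The case $s=1$ gives Theorem \ref{B}.
\end{proof}

\subsection{An effective bound for Seshadri constants}

\begin{proof}[Proof of Corollary \ref{C}]
We may assume that $X$ is smooth. By Theorem \ref{A}, at a very general point $x$ the divisor $K_X+(N_s+1)L$ separates $s$-jets for every $s$. Let $C$ be an irreducible curve through $x$. Choose a section of order $s$ at $x$ whose leading form does not vanish identically on the tangent cone of $C$. This section does not vanish on $C$, so
\[\big(K_X+(N_s+1)L\big)\cdot C\ge s\,\mult_xC.\]
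Since $N_s/s\to(n+1)/2$, we obtain $L\cdot C\ge\frac2{n+1}\mult_xC$.
\end{proof}

\begin{remark}\label{limit}
The same argument shows that Conjecture \ref{conj} implies $\varepsilon(L;x)\ge1$ at very general points. A proof would have to use more about $L$ than the inequalities \eqref{deg}, which are all that we used in \S\ref{tech}.

Indeed, let $(X,\Theta)$ be the Jacobian of a very general hyperelliptic curve of genus $n\ge2$, and let $L=\frac3n\Theta$. The class of a subvariety $Z$ of dimension $d$ is a positive integer multiple of $\Theta^{n-d}/(n-d)!$. So $\Theta^d\cdot Z\ge n!/(n-d)!\ge(n/3)^d$, and \eqref{deg} holds. The image of the curve under $P\mapsto2P-g^1_2$ has degree $4n$, and all $2n+2$ Weierstrass points map to the origin. Hence $\varepsilon(L;x)\le6/(n+1)$ for every $x$. Under the hypothesis \eqref{deg} alone, the constant $2/(n+1)$ and the growth rate $(n+1)/2$ of $N_s$ are therefore optimal up to a factor of three.
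\end{remark}

\end{document}
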